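\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Def}[subsection]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\jb}[1]{\langle #1\rangle}

\newenvironment{proofof}[1]{\medskip\noindent{\sc Proof of #1.}}{\quad$\square$\medskip}

\title[Lattice Trees with Free Boundary Conditions]
{Lattice Trees with Free Boundary Conditions\\ and the Critical Dimension Sixteen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate the transition of spread-out lattice trees confined to a large dilate $RD$ of a bounded convex domain $D\subset\R^d$, $d>8$. It is shifted from the bulk critical point by a constant multiple of $(\Theta+o(1))R^{-4}$, where $\Theta$ is the supremum of those $t$ for which the equation
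\[
\triangle w=w^2+t \quad\mbox{in } D
\]
has a solution.

For $9\le d\le 15$ we give bilateral estimates for the susceptibility and the two-point function up to the shifted point. They have the same form as on the torus, including the plateau, as conjectured by Liu, Park, and Slade.

We also show that the conjecture fails in high dimensions. For a ball with $d\ge16$, and for a cube with $d\ge 200$, the rescaled susceptibility stays bounded up to the transition, and the plateau estimate holds at no value of the fugacity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $d>8$, and let $L$ be a positive integer. We join $x,y\in\Z^d$ by an edge if $0<\Vert x-y\Vert_\infty\le L$, and denote by $J$ the uniform probability distribution on the neighbors of the origin. A \textit{lattice tree} is a finite, nonempty, connected subgraph $T$ without cycles. This is the standard model of a branched polymer. The weight of $T$ at fugacity $p>0$ is
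\[
W_p(T)=p^{|T|}\prod_{\{x,y\}\in T}J(x-y),
\]
where $|T|$ is the number of vertices. (Counting edges instead changes all weights by one factor of $p$.) Throughout, $L\ge L_0(d)$ is fixed and large.

Let $p_c$ be the radius of convergence of $\sum_{T\ni0}W_p(T)$. Hara and Slade \cite{HS} proved that $\sum_{T\ni 0}|T|\,W_p(T)\asymp(p_c-p)^{-1/2}$ as $p\uparrow p_c$. By \cite{HHS}, there is $A>0$ such that
\begin{equation}\label{Gamma}
\Gamma(x):=\sum_{T\ni0,x}W_{p_c}(T)\sim A\,|x|^{2-d},\qquad |x|\to\infty .
\end{equation}
In particular, $\Gamma(x)\asymp\jb{x}^{2-d}$, where $\jb{x}=1+|x|$.

Let $D\subset\R^d$ be a bounded, open, convex set containing $0$. For a large integer $R$, let $\Lambda=RD\cap\Z^d$ and $V=|\Lambda|\asymp R^d$. We consider the two-point function and the susceptibility with \textit{free boundary conditions},
\begin{equation}\label{Gchi}
G_p(x,y)=\sum_{T\subset\Lambda,\ T\ni x,y}W_p(T),\qquad
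\chi(p)=\frac1V\sum_{x,y\in\Lambda}G_p(x,y).
\end{equation}

If $\Lambda$ is replaced with a discrete torus of volume $V$, then by a theorem of Liu and Slade \cite{LS},
\begin{equation}\label{plateau}
\chi(p)\asymp V^{1/4},\qquad G_p(x,y)\asymp\jb{x-y}^{2-d}+V^{-3/4}
\end{equation}
at $p=p_c-cV^{-1/2}$, for a suitable $c>0$. The constant term is called the \textit{plateau}. See \cite{HMS} for the corresponding result on percolation.

A free boundary changes the behavior at $p_c$ itself. This was proved in \cite{CH} for percolation and in \cite{CJN} for the Ising model. In the physics literature the periodic behavior is expected to reappear at a shifted, pseudocritical point (see, e.g., \cite{KB}), and this is known for the hierarchical $|\varphi|^4$ model (\cite{MPS}, \cite{PS}). Liu, Park, and Slade (\cite{LPS}, Sec.~VII) conjectured that it does so in general above the upper critical dimension. For lattice trees in a cube, their conjecture says that there is a point at distance ${\rm const}\cdot R^{-4}$ above $p_c$, with a window of width $V^{-1/2}$ around it, in which the susceptibility has order $V^{1/4}$ and the two-point function is asymptotic to $\Gamma$ plus a plateau of order $V^{-3/4}$. They also predict the limiting profile inside the window.

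We read the plateau, as on the torus, as an estimate for pairs of points. The following definition retains only its upper bound.

\begin{Def}\label{flatdef}
A sequence of fugacities $p_R$, defined for infinitely many $R$, is called \textbf{flat} if $\chi(p_R)/R^2\to\infty$ and, for some constant $C$,
\begin{equation}\label{flat}
\chi(p_R)\le CV^{1/4},\qquad
G_{p_R}(x,y)\le 2\,\Gamma(x-y)+C\,\frac{\chi(p_R)}{V},\quad x,y\in\Lambda .
\end{equation}
\end{Def}

Our results involve the number
\begin{equation}\label{Theta}
\Theta=\sup\{t\ge 0:\ \triangle w=w^2+t \mbox{ has a solution } w\in C^2(D)\}.
\end{equation}
No sign or boundary condition is imposed on $w$. We will see in \S\ref{sec2} that $0<\Theta<\infty$. We parametrize the fugacity by
\begin{equation}\label{pt}
p(t)=p_c\,\exp\Big(\frac{t}{bR^4}\Big),\qquad t\ge0,
\end{equation}
where $b=b(d,L)>0$ is the constant in Theorem \ref{known} below.

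\begin{Thm}\label{location}
Let $d>8$. For every $t\ge 0$ with $t\ne\Theta$, the limit
\[
\phi(t)=\lim_{R\to\infty}R^{-2}\chi(p(t))
\]
exists. It is positive and finite if $t<\Theta$, and infinite if $t>\Theta$.
\end{Thm}

The way in which the transition is approached depends on the dimension.

\begin{Thm}\label{low}
Let $9\le d\le15$. There exist $p^*_R=p(\Theta+o(1))$ such that the following statements hold for large $R$.

\vspace{0.1in}

(A) Uniformly for $p_c\le p\le p_R^*$, estimates \eqref{flat} hold with $p$ in place of $p_R$, and
\begin{equation}\label{law}
\chi(p)\asymp\big(p_R^*-p+V^{-1/2}\big)^{-1/2}.
\end{equation}

\vspace{0.1in}

(B) Let $M>0$, and let $E\subset D$ be compact. Then \eqref{plateau} holds uniformly for $p_R^*-MV^{-1/2}\le p\le p^*_R$ and $x,y\in RE\cap\Z^d$.
\end{Thm}

\begin{Thm}\label{high}
Suppose that $D$ is the unit ball and $d\ge16$, or that $D=(-1,1)^d$ and $d\ge200$.

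\vspace{0.1in}

(A) The function $\phi$ is bounded on $[0,\Theta)$. There is no choice of $p_R^*\ge p_c$ for which \eqref{law} holds on $[p_c,p_R^*]$.

\vspace{0.1in}

(B) There is no flat sequence.
\end{Thm}

Thus the conjecture is false in general. In balls, the periodic scaling reappears if and only if $d\le15$.

\vspace{0.1in}

\noindent{\bf Remarks.} 1. The threshold is the Joseph--Lundgren dimension \cite{JL} of the quadratic nonlinearity. Let $w_t$ be the largest solution of the equation in \eqref{Theta}. The limiting susceptibility is governed by the Schr\"odinger operator $-\triangle+2w_t$. For $d\le15$, the potential $w_t$ stays bounded below as $t\uparrow\Theta$, and the susceptibility diverges. In the setting of Theorem \ref{high}, $w_t$ becomes singular at the origin, but the operator stays coercive by Hardy's inequality.

2. Our pointwise bounds treat $G_p$ as a perturbed Green's function, and estimate it from both sides by the first step of its Neumann expansion. For Schr\"odinger operators, estimates in terms of the first term of this expansion are found in \cite{CZ} and, for general potentials, in \cite{FV}. A related upper bound for percolation is obtained by sprinkling in \cite{Sup}. The lace expansion enters only through the known results at $p_c$ collected in Theorem \ref{known}.

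3. We do not determine the profile inside the window for $d\le 15$, and Theorem \ref{low} gives no upper bounds above $p_R^*$. For cubes, the dimensions $16\le d\le199$ remain undecided.

\section{Critical trees and the equation $\triangle w=w^2+t$}\label{sec2}

Constants $c,C$ may depend on $d$, $L$, and $D$, unless they are called absolute. They never depend on $R$.

For $T\ni0$, let $T_n$ be the set of vertices at distance $n$ from $0$ in $T$, and let ${\rm ht}(T)$ be the largest $n$ with $T_n\neq\emptyset$. Put
\[
\tau_n(x)=\sum_{T\ni 0:\ x\in T_n}W_{p_c}(T).
\]
Let $\N_x$ be the canonical measure of a super-Brownian motion $(X_s)$ started at $x$, and let $\zeta$ be its extinction time. Its occupation measure $\mu=\int_0^\infty X_s\,ds$ has total mass $\sigma$ and compact support $\cR$, the range. Multiplying $X$ and $\N_x$ by constants, we may arrange that $w(x)=\N_x(1-e^{-\mu(f)})$ solves $\triangle w=w^2-f$ for test functions $f\ge0$.

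We will use the following known results. Statement (A) is \cite{HHS}, Theorem 1.2 and Proposition 2.2. For (B), see \cite{Hol} and \cite{HP}. The three limits in (C) are due to \cite{HH}, \cite{HHP}, and \cite{HP}, respectively.

\begin{Thm}\label{known}
Let $d>8$ and $L\ge L_0(d)$.

\vspace{0.1in}

(A) Relation \eqref{Gamma} holds, $\Gamma(0)\le2$, and $\Gamma(x)\le\beta\jb{x}^{2-d}$ for $x\ne0$, where $\beta\to0$ as $L\to\infty$.

\vspace{0.1in}

(B) We have $\sum_x\tau_n(x)\le C$ and $\sum_x|x|^6\tau_n(x)\le Cn^3$. The trees $T\ni0$ which leave the ball $B(0,r)$ have total $W_{p_c}$-weight at most $Cr^{-2}$.

\vspace{0.1in}

(C) There are $a,b>0$, and a super-Brownian motion normalized as above, with the following property. Let $\Q_R$ be the measure $aR^2W_{p_c}$ on trees containing $0$, and let
\[
X^R_s=\frac1{bR^2}\sum_{x\in T_{\lfloor sR^2\rfloor}}\delta_{x/R}.
\]
For each $s>0$, $\Q_R({\rm ht}>sR^2)\to\N_0(\zeta>s)$. Conditioned on these events, $X^R$ converges in law to $X$ in the Skorokhod space, and the vertex set $T/R$ converges in law to $\cR$ in the Hausdorff metric.
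\end{Thm}

Since $d>8$, statement (A) shows that
\begin{equation}\label{eps}
\varepsilon:=\sup_x\,J*\Gamma^{*4}(x)\to0\qquad\mbox{as } L\to\infty .
\end{equation}
We choose $L_0$ so that $\varepsilon$ is smaller than a suitable absolute constant.

In a graph of degree $N$, at most $(eN)^{n-1}$ subtrees with $n$ vertices contain a given vertex. Hence $p_c\ge1/e$. Splitting a tree at the branch point of $x,y,z$ into three edge-disjoint trees gives the tree-graph inequality
\begin{equation}\label{treegraph}
\sum_{T\subset\Lambda,\ T\ni x,y,z}W_p(T)\le e^2\sum_{\xi\in\Lambda}G_p(x,\xi)\,G_p(y,\xi)\,G_p(z,\xi),\qquad p\ge p_c .
\end{equation}
Let $g_p(x)=G_p(x,x)$ and $S_p(x)=\sum_yG_p(x,y)$, both extended by zero outside $\Lambda$. Then
\begin{equation}\label{deriv}
p\,\partial_pg_p=S_p,\qquad p\,\partial_pS_p\le e^2(\max S_p)^3,\qquad \max S_{p_c}\le CR^2 .
\end{equation}
We define
\begin{equation}\label{vR}
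v_t^R(x)=aR^2\big(g_{p(t)}(x)-g_{p_c}(x)\big)=\sum_{k\ge1}t^k\,m_k^R(x),
\end{equation}
so that $m_k^R\ge0$ and $\partial_tv^R_t=(a/b)R^{-2}S_{p(t)}$. The continuum counterparts are
\[
v_t=\sum_{k\ge1}t^km_k,\qquad m_k(x)=\frac1{k!}\,\N_x(\sigma^k;\ \cR\subset D).
\]

We recall some standard facts (\cite{Dyn}, \cite{LG}). For $t\le0$, the function
\[
w_t(x)=\N_x\big(1-e^{t\sigma}1_{\{\cR\subset D\}}\big)
\]
solves $\triangle w=w^2+t$ in $D$. The function $w_0\ge 0$ is the maximal solution for $t=0$, and it dominates every continuous subsolution. Finally, $m_1$ is at most the solution of $-\triangle m=1$ in $D$ with zero boundary values. We write
\[
\cL=-\triangle+2w_0 .
\]

\begin{Lemma}\label{moments}
The functions $m_k$ are smooth in $D$, continuous in $\overline D$, and vanish on $\partial D$. They satisfy $m_k\le C^k$ and
\begin{equation}\label{rec}
\cL m_1=1,\qquad \cL m_k=\sum_{j=1}^{k-1}m_j\,m_{k-j},\quad k\ge2 .
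\end{equation}
For each $k$, $\max_{x\in\Lambda}|m^R_k(x)-m_k(x/R)|\to0$. In particular, $\chi(p_c)\asymp R^2$.
\end{Lemma}

\begin{proof}
Integrating \eqref{deriv}, we find $t_0>0$ such that
\begin{equation}\label{small}
\max S_{p(t)}\le CR^2,\qquad \max v_t^R\le Ct,\qquad 0\le t\le t_0 .
\end{equation}
Hence $m_k^R\le C^k$.

Let $\mu^R=\int_0^\infty X^R_s\,ds$. Its mass is $\sigma_R=|T|/(bR^4)$. Under the conditioning in Theorem \ref{known}(C), the rescaled heights are tight, and so $\mu^R$ converges in law to $\mu$. Any limit $(\mu,K)$ of the pairs $(\mu^R,T/R)$ satisfies ${\rm supp}\,\mu\subset K$. These two sets have the same law, so they are equal a.s. Thus $(\sigma_R,T/R)$ converges jointly to $(\sigma,\cR)$.

Suppose that $x_R/R\to x\in D$. We have
\[
k!\,m^R_k(x_R)=\Q_R(\sigma_R^k;\ x_R+T\subset RD).
\]
Let $D_r=x+r(D-x)$. By convexity, the events $\{\cR\subset\overline{D_r},\ \cR\not\subset D_r\}$, $r>0$, are disjoint. By scaling, their $\N_x$-measures are proportional to $r^{-2}$. They are therefore null. Since $m^R_{k+1}$ is bounded, the part of the above integral over $\{{\rm ht}>sR^2\}$ converges to $\N_x(\sigma^k;\ \cR\subset D,\ \zeta>s)$. By Theorem \ref{known}(B),
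\[
\Q_R(\sigma_R;\ {\rm ht}\le sR^2)\le C(s+R^{-2}).
\]
Cauchy's inequality and the bound on $m^R_{2k-1}$ show that the remaining part is at most $C_k(s+R^{-2})^{1/2}$. Letting $s\to0$, we obtain $m_k^R(x_R)\to m_k(x)$. In particular, $m_k\le C^k$.

Since $m_k^2\le C_k\,m_1m_{2k-1}$, each $m_k$ tends to $0$ at $\partial D$. If $x_R/R\to x\in\partial D$, we apply the preceding paragraph to $rD$, $r>1$. This gives
\[
\limsup m_k^R(x_R)\le r^{4k-2}m_k(x/r),
\]
and the right side tends to $0$ as $r\downarrow1$. Convergence along all convergent sequences $x_R/R$ implies continuity of the limit and uniform convergence.

For small $t<0$ we have $v_t=w_0-w_t$, and so $\cL v_t=v_t^2+t$. Comparing coefficients gives \eqref{rec} in the sense of distributions, and hence smoothness. By the strong maximum principle $m_1>0$ in $D$, which yields the last assertion.
\end{proof}

In the next lemma, the truncation is that of Brezis, Cazenave, Martel, and Ramiandrisoa \cite{BCMR}.

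\begin{Lemma}\label{pde}
We have $0<\Theta<\infty$. If $t>\Theta$, then $\int_Dv_t\,dx=\infty$. If $0\le t<\Theta$, then the series for $v_t$ and $\dot v_t=\partial_tv_t$ converge uniformly in $D$, and
\begin{equation}\label{veq}
\cL v_t=v_t^2+t,\qquad (\cL-2v_t)\,\dot v_t=1 .
\end{equation}
In this case $w_t:=w_0-v_t$ solves $\triangle w=w^2+t$, and it dominates every continuous distributional subsolution in $D$.
\end{Lemma}

\begin{proof}
We first prove a comparison principle: if $0\le z\in L^2_{loc}(D)$, then
\begin{equation}\label{comp}
\cL z\ge z^2+t\ \Longrightarrow\ v_t\le z\quad\mbox{a.e.}
\end{equation}
Let $v^{(n)}=\sum_{k\le n}t^km_k$. By \eqref{rec}, $\cL v^{(n+1)}\le(v^{(n)})^2+t$. If $v^{(n)}\le z$, then $(v^{(n+1)}-z)_+$ is subharmonic by Kato's inequality. It tends to $0$ at $\partial D$, and hence vanishes. Now \eqref{comp} follows by induction.

Suppose next that $v_{t'}\in L^1_{loc}(D)$ and $0<t<t'$. By monotone convergence, $v_{t'}^2\in L^1_{loc}(D)$ and $\cL v_{t'}=v_{t'}^2+t'$. Define $\Phi$ by
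\[
\int_0^{\Phi(r)}\frac{ds}{s^2+t}=\int_0^r\frac{ds}{s^2+t'} .
\]
Then $\Phi$ is bounded and increasing, $\Phi(r)\le r$, and $\Phi''=2(\Phi-r)\Phi'/(r^2+t')\le0$. Thus $\Phi(r)\ge r\Phi'(r)$, and Kato's inequality gives
\[
\cL\,\Phi(v_{t'})\ge\Phi'(v_{t'})\,\cL v_{t'}=\Phi(v_{t'})^2+t .
\]
By \eqref{comp}, $v_t$ is bounded. Since $t<t'$ is arbitrary, both series converge uniformly for such $t$. Hence \eqref{veq} holds, and $w_0-v_t$ is a classical solution. It follows that $t'\le\Theta$. This proves the assertion for $t>\Theta$. It also shows that $\Theta>0$, because $m_k\le C^k$.

If $w$ is continuous and $\triangle w\ge w^2+t$, then $z=w_0-w\ge0$ satisfies the hypothesis of \eqref{comp}. So $v_t\le w_0-w$. Together with the preceding paragraph, this proves the assertions for $t<\Theta$. Finally, for a fixed nonzero $\psi\in C_0^\infty(D)$, any solution satisfies
\[
t\int\psi^4\le\int\big(w\,\triangle\psi^4-w^2\psi^4\big)\le C,
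\]
since $|\triangle\psi^4|\le C\psi^2$. Thus $\Theta<\infty$.
\end{proof}

\begin{Def}
The domain $D$ is called \textbf{tame} if $\sup_{0\le t<\Theta}\Vert v_t\Vert_\infty<\infty$.
\end{Def}

\section{Pointwise estimates for $G_p$}\label{sec3}

Let $T\ni x,y$, and let $x=x_0,\dots,x_n=y$ be the path joining these points in $T$, called the backbone. Deleting its edges leaves disjoint trees $T^0,\dots,T^n$, called the ribs. By telescoping,
\begin{equation}\label{tele}
\begin{aligned}
(W_p-W_{p_c})(T)&=\prod_{j=1}^nJ(x_j-x_{j-1})\\
&\quad\times\sum_{i=0}^n\ \prod_{j<i}W_{p_c}(T^j)\ (W_p-W_{p_c})(T^i)\ \prod_{j>i}W_p(T^j).
\end{aligned}
\end{equation}
This identity takes the place of the resolvent equation. The role of the potential is played by $g_p-g_{p_c}$.

\begin{Lemma}\label{upper}
Suppose that $p=p(t)$ and $\max v^R_t\le K$. Then
\begin{equation}\label{upperest}
S_p(x)\le C_K\,\chi(p),\qquad G_p(x,y)\le2\,\Gamma(x-y)+C_K\frac{\chi(p)}V,\qquad x,y\in\Lambda .
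\end{equation}
\end{Lemma}

\begin{proof}
In the $i$-th term of \eqref{tele}, the rib $T^i$ and the parts of $T$ before and after it are disjoint. Dropping this constraint gives the entrywise inequality of matrices on $\Lambda$
\[
G_p\le G_{p_c}+(I+G_{p_c}J)\,U\,(I+JG_p),\qquad U={\rm diag}\,(g_p-g_{p_c}).
\]
Let $P(x,y)=R^{-2}\jb{x-y}^{2-d}$. Since $U\le K/(aR^2)$,
\begin{equation}\label{born}
G_p\le G_{p_c}+C_KP+C_KPG_p .
\end{equation}
As ${\rm diam}\,\Lambda\le CR$, the usual convolution estimates for Riesz kernels give
\[
P^j(x,y)\le C_jR^{-4}\jb{x-y}^{4-d}\quad(j\ge2),\qquad P^d(x,y)\le CR^{-d}.
\]
We iterate \eqref{born} $d$ times and use $G_{p_c}\le CR^2P$. The result is
\begin{equation}\label{iter}
G_p(x,y)\le\Gamma(x-y)+C_KR^{-2}\jb{x-y}^{4-d}+C_KR^{-d}S_p(y).
\end{equation}
Summing over $y$ gives $S_p(x)\le C_K(R^2+\chi(p))$. This is the first assertion, because $\chi(p)\ge cR^2$. The middle term of \eqref{iter} is at most $\Gamma(x-y)$ if $\jb{x-y}\le c_KR$, and at most $C_KR^{2-d}$ otherwise. The second assertion follows.
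\end{proof}

The next lemma is a version of the differential inequality of \cite{BFG} and \cite{HS}, which is modeled on \cite{AN}. We use $\ell^3$ norms in place of translation invariance, so that $L_0$ does not depend on $K$ or $D$.

\begin{Lemma}\label{diff}
For every $K$ there is $\lambda=\lambda(K)>0$ with the following property. If $R$ is large, $p=p(t)$, $\max v_t^R\le K$, and $\chi(p)\le\lambda V^{1/4}$, then
\[
c\,\chi(p)^3\le p\,\chi'(p)\le C_K\,\chi(p)^3 .
\]
\end{Lemma}

\begin{proof}
The upper bound follows from \eqref{deriv} and \eqref{upperest}. For the lower bound, let
\begin{equation}\label{H}
H(x)=\big(2\Gamma(x)+\theta\big)\,1_{\{|x|\le R\,{\rm diam}\,D\}},
\end{equation}
with $\theta=C_K\chi(p)/V$. Then $G_p(x,y)\le H(x-y)$ and $\Vert H\Vert_1\le C_K\chi(p)$. Hence, for small $\lambda$,
\[
\sup J*H^{*4}\le16\varepsilon+4\theta\Vert H\Vert_1^3\le16\varepsilon+C_K\lambda^4\le17\varepsilon .
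\]
Since $H(0)\ge2/e$, we also have $\sup J*H^{*2}\le34\varepsilon$.

Write $S=S_p$. The quantity $Vp\chi'(p)=\sum_T|T|^3W_p(T)$ counts trees with three marked vertices. We keep only those obtained by joining a vertex $y$, by three edges, to three trees which carry one mark each, are pairwise disjoint, and avoid $y$. This decomposition is unique. Let
\[
Q(y,z)=\sum_{y'}J(y-y')\sum_{T\subset\Lambda,\ T\ni y',z}|T|\,W_p(T).
\]
By a union bound,
\[
V\chi'(p)\ge\sum_{y\in\Lambda}\Big[(J*S)^3(y)-3\,(J*S)^2(y)\,Q(y,y)-3\,(J*S)(y)\sum_zQ(y,z)^2\Big].
\]
It follows from \eqref{treegraph} that
\begin{align*}
Q(y,y)&\le e^2\sum_\xi(J*H)(\xi)\,H(\xi)\,S(y+\xi),\\
\sum_zQ(y,z)^2&\le e^4\sum_{\xi,\xi'}(J*H)(\xi)\,H^{*2}(\xi-\xi')\,(J*H)(\xi')\,S(y+\xi)\,S(y+\xi').
\end{align*}
The two kernels have total mass at most $34\varepsilon$. By H\"older's inequality in $y$, the subtracted terms add up to at most $C\varepsilon\Vert S\Vert_3^3$, with $C$ absolute.

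Cutting the first edge of the backbone gives $S\le g_p\,(1+J*S)$, and $g_p\le3$ for large $R$. Also $\Vert S\Vert_3^3\ge V\chi(p)^3\ge cVR^6$. Hence $\Vert J*S\Vert_{\ell^3(\Lambda)}\ge\frac14\Vert S\Vert_3$ for large $R$. Since $\varepsilon$ is small, $V\chi'(p)\ge c\Vert S\Vert_3^3\ge cV\chi(p)^3$.
\end{proof}

Given $K>0$, let $t_R=t_R(K)$ be the first $t\ge 0$ at which
\begin{equation}\label{stop}
\mbox{(i)}\quad\chi(p(t))=\lambda(K)\,V^{1/4},\qquad\mbox{or}\qquad\mbox{(ii)}\quad\max v^R_t=K .
\end{equation}
Since $R^2=o(V^{1/4})$, it follows from \eqref{small} that $t_R\ge c_K>0$ for large $R$. Let $\phi_R(t)=R^{-2}\chi(p(t))$. Lemma \ref{diff} says that $\phi_R'\asymp\phi_R^3$ on $[0,t_R]$. Consequently,
\begin{equation}\label{ode}
\phi_R(t)^{-2}\asymp\phi_R(t_R)^{-2}+t_R-t,\qquad0\le t\le t_R,
\end{equation}
with constants depending on $K$. Taking $t=0$ shows that $t_R$ is bounded.

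\begin{Lemma}\label{dich}
Suppose that $t_R\to t_\infty$ along a subsequence. Then $t_\infty\le\Theta$. For $0\le t<t_\infty$, $v_t^R$ and $\partial_tv^R_t$ converge uniformly, after rescaling, to $v_t$ and $\dot v_t$ along this subsequence.

If (i) holds along the subsequence, then $t_\infty=\Theta$, and $\int_D\dot v_t\,dx\to\infty$ as $t\uparrow\Theta$. If (ii) holds along the subsequence, then $\sup_{t<t_\infty}\Vert v_t\Vert_\infty=K$.
\end{Lemma}

\begin{proof}
We have $m_k^R\le Kt_R^{-k}$. Together with Lemma \ref{moments}, this gives the convergence, and $v_t\le K$ for $t<t_\infty$. By Lemma \ref{pde}, $t_\infty\le\Theta$.

In case (i), $\phi_R(t_R)\to\infty$. Passing to the limit in \eqref{ode} gives $\int_D\dot v_t\,dx\asymp(t_\infty-t)^{-1/2}$. By Lemma \ref{pde}, this is impossible if $t_\infty<\Theta$.

In case (ii), we note that $\partial_tv_t^R\le C_K(t_R-t)^{-1/2}$, by \eqref{upperest} and \eqref{ode}. Integrating from $t$ to $t_R$ and passing to the limit, we obtain $K\le\Vert v_t\Vert_\infty+C_K(t_\infty-t)^{1/2}$.
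\end{proof}

\begin{proofof}{Theorem \ref{location}}
Let $t<t'<\Theta$, and choose $K>\Vert v_{t'}\Vert_\infty$. By Lemma \ref{dich}, every limit point of $t_R(K)$ is at least $t'$. Hence, along the full sequence,
\begin{equation}\label{conv}
\max_{x\in\Lambda}\Big(|v^R_t(x)-v_t(x/R)|+|\partial_tv^R_t(x)-\dot v_t(x/R)|\Big)\to0,\qquad0\le t<\Theta .
\end{equation}
In particular,
\begin{equation}\label{phi}
\phi(t)=\frac b{a|D|}\int_D\dot v_t\,dx\in(0,\infty).
\end{equation}
If $t>\Theta$, then Lemma \ref{moments} and Fatou's lemma give $\liminf\phi_R(t)\ge c\,t^{-1}\int_Dv_t\,dx$. This is infinite by Lemma \ref{pde}.
\end{proofof}

\section{Existence of the plateau}\label{sec4}

The proof of Theorem \ref{low} requires a lower bound for $G_p$, and a uniform bound for $v_t$. We begin with the lower bound at $p_c$.

\begin{Lemma}\label{inside}
There is $\eta=\eta(d,L)\in(0,\frac12)$ such that $G_{p_c}(x,y)\ge\frac12\Gamma(x-y)$ whenever $x,y\in\Lambda$ and $\jb{x-y}\le2\eta\,{\rm dist}\,(x,\partial(RD))$.
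\end{Lemma}

\begin{proof}
Let $r$ be large and $\jb{x-y}\le r/4$. It suffices to show that the trees $T\ni x,y$ which leave $B(x,2r)$ have critical weight at most $Cr^{-2}\jb{x-y}^{4-d}$.

Consider first the trees in which some rib reaches distance $r$ from its root. Cutting out that rib and using Theorem \ref{known}(B), we bound their weight by $Cr^{-2}\,\Gamma^{*2}(x-y)$, as required.

In the remaining trees the backbone leaves $B(x,r)$. It then contains a segment in the annulus $Y=\{z:\ r/2\le|z-x|\le2r\}$ whose endpoints are at least $r/3$ apart. Let $N_1$ be the number of backbone vertices in $Y$, and let
\[
N_2=\sum_{0<j-i\le r^2,\ \ x_i,x_j\in Y}\frac{|x_j-x_i|^6}{(j-i)^3}.
\]
Any points $z_0,\dots,z_n$ satisfy
\[
|z_n-z_0|^6\le Cn\,\Sigma,\qquad \Sigma=\sum_{i<j}\frac{|z_j-z_i|^6}{(j-i)^3}.
\]
This is a discrete form of the inequality of \cite{GRR}. Indeed, by Jensen's inequality, the means of the first $m$ and the first $m'$ points differ by at most $(Cm\Sigma)^{1/6}$ if $m\le m'\le2m$. One sums over dyadic $m$, starting from either end.

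Hence $N_1\ge r^2$, or else $N_2\ge cr^4$. Cutting the tree at the marked backbone vertices, we obtain
\begin{align*}
\sum_{T\ni x,y}N_1\,W_{p_c}(T)&\le Cr^{4-d},\\
\sum_{T\ni x,y}N_2\,W_{p_c}(T)&\le Cr^{4-d}\sum_{1\le n\le r^2}n^{-3}\sum_z|z|^6\tau_n(z)\le Cr^{6-d}.
\end{align*}
So the remaining trees have weight at most $Cr^{2-d}$.
\end{proof}

Let $(p_R)$ be a flat sequence, and write $\chi=\chi(p_R)$. Given probability vectors $f_R$ on $\Lambda$, put
\[
h_R(y)=\frac V\chi\sum_zG_{p_R}(y,z)\,f_R(z).
\]
By \eqref{flat}, $h_R\le C+2V\chi^{-1}\,\Gamma*f_R$. The average of the last term over $\Lambda$ is $O(R^2/\chi)=o(1)$. Hence, along a subsequence,
\begin{equation}\label{weak}
R^{-d}\sum_{y\in\Lambda}h_R(y)\,\delta_{y/R}\to h\,dy\quad\mbox{weakly},\qquad0\le h\le C .
\end{equation}
With $\delta(x)={\rm dist}\,(x,\partial D)$, we define the continuous function
\[
\Psi_t(x)=\frac A{4a}\int_{B(x,\eta\delta(x))}\frac{v_t(y)\,h(y)}{|x-y|^{d-2}}\,dy,\qquad x\in D,\quad 0<t<\Theta .
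\]

\begin{Lemma}\label{lower}
Suppose that \eqref{weak} holds, $x_R/R\to x\in D$, and $\Gamma^{*4}*f_R(x_R)\to0$. Then
\[
\liminf_{R\to\infty}h_R(x_R)\ge\Psi_t(x),\qquad0<t<\Theta .
\]
\end{Lemma}

\begin{proof}
By Theorem \ref{location}, $p_R\ge p(t)$ for large $R$. Let $0\le\psi\le1$ be continuous, with compact support in $B(x,\eta\delta(x))$, and equal to zero in $B(x,3\rho)$ for some $\rho>0$. In this proof, constants which are not absolute may depend on $t$ and $\psi$.

For $y\in\Lambda$, let $J_y(T)=\sum_{y'\in T}J(y-y')$. Define three measures on trees in $\Lambda$ by
\begin{align*}
\nu_1(T)&=W_{p_c}(T)\,J_y(T)\,1_{\{x_R\in T\}},\\
\nu_2(T)&=(W_{p(t)}-W_{p_c})(T)\,1_{\{y\in T\}},\\
\nu_3(T)&=V\chi^{-1}\,W_{p_R}(T)\,J_y(T)\sum_{z\in T}f_R(z).
\end{align*}
Let $M_i$ be the mass of $\nu_i$, and let $\nu_i[z]=\nu_i\{T:\ z\in T\}$. In \eqref{tele} we keep the terms with $0<i<n$, put $y=x_i$, and lower the fugacity in the $i$-th rib from $p_R$ to $p(t)$. These terms correspond to triples of pairwise disjoint trees, weighted by $\nu_1\times\nu_2\times\nu_3$. A union bound gives
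\begin{equation}\label{incl}
h_R(x_R)\ge\sum_y\psi(y/R)\Big[M_1M_2M_3-\sum_{i<j}M_l\sum_z\nu_i[z]\,\nu_j[z]\Big],
\end{equation}
where $\{i,j,l\}=\{1,2,3\}$.

Consider the functions
\[
F_1=\Gamma(x_R-\cdot\,),\qquad F_2=\frac{v^R_t}{aR^2},\qquad F_3=h_R
\]
on $\Lambda$, extended by zero. Let $J_1=J_3=J$, and let $J_2$ be the unit mass at $0$. Let $H_1=H_2$ be given by \eqref{H} with $\theta=CR^{2-d}$, and $H_3$ with $\theta=C\chi/V$. Then $H_1$ dominates $G_{p(t)}$, by \eqref{conv} and Lemma \ref{upper}, and $H_3$ dominates $G_{p_R}$.

We have $M_i=J_i*F_i(y)$ for $i=2,3$. By Lemma \ref{inside}, $\frac12J*F_1(y)\le M_1\le J*F_1(y)$ whenever $\psi(y/R)\ne0$. Moreover, by \eqref{treegraph},
\[
\nu_i[z]\le e^2\sum_\xi(J_i*H_i)(\xi)\,H_i(z-y-\xi)\,F_i(y+\xi).
\]
For $i=2$, this is obtained by applying \eqref{treegraph} to $p\,\partial_pG_p(y,z)$ and integrating from $p_c$ to $p(t)$. Hence the subtracted term in \eqref{incl} with indices $i<j$ is at most $\sum_\xi k_{ij}(\xi)\,I_R(\xi)$. Here $\xi=(\xi_1,\xi_2,\xi_3)$, and
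\begin{align*}
k_{ij}(\xi)&=e^4\,(J_i*H_i)(\xi_i)\,(H_i*H_j)(\xi_i-\xi_j)\,(J_j*H_j)(\xi_j)\,J_l(\xi_l),\\
I_R(\xi)&=\sum_y\psi(y/R)\,F_1(y+\xi_1)\,F_2(y+\xi_2)\,F_3(y+\xi_3).
\end{align*}

We expand the four factors $H$ in $k_{ij}$ according to \eqref{H}. The term which contains only $2\Gamma$ is bounded by a kernel independent of $R$. Its mass is at most $16e^4\varepsilon$, because at least one of $J_i,J_j$ equals $J$. Since $\Vert H_1\Vert_1\le CR^2$ and $\Vert H_3\Vert_1\le C\chi$, the other terms have total mass at most
\begin{equation}\label{rest}
C\chi^2R^{4-d}\le CR^{4-d/2}\to0 .
\end{equation}

Write $F_1=F_1'+F_1''$, where $F_1''$ is the restriction of $F_1$ to $B(x_R,\rho R)$. Split $I_R=I_R'+I_R''$ accordingly. Since $F_1'\le CR^{2-d}$, $F_2\le CR^{-2}$, and $\Vert F_3\Vert_1\le CR^d$, the sums $I'_R(\xi)$ are uniformly bounded. For fixed $\xi$, it follows from \eqref{Gamma}, \eqref{conv}, and \eqref{weak} that
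\[
I_R'(\xi)\to I:=\frac Aa\int\psi(y)\,\frac{v_t(y)\,h(y)}{|x-y|^{d-2}}\,dy .
\]
Thus the positive term in \eqref{incl} is at least $I/2-o(1)$. The contribution of $I_R'$ to the subtracted terms is at most $48e^4\varepsilon I+o(1)$.

It remains to estimate the contribution of $I_R''$. There $|\xi_1|\ge\rho R$, and so $k_{23}(\xi)=0$ and $(J*H_1)(\xi_1)\le CR^{2-d}$. In the term with $k_{12}$, we bound $F_2$ by $CR^{-2}$ and sum over $\xi_2$, using $H_1^{*3}(\xi_1)\le CR^{6-d}$. This gives the bound
\[
CR^{2-d}\,R^{-2}\,R^{6-d}\,\Vert F_1''\Vert_1\,\Vert F_3\Vert_1\le CR^{8-d}.
\]
In the term with $k_{13}$, we fix $y+\xi_1$ and $y+\xi_3$, and sum $(J*H_3)(\xi_3)$ over $y$. This sum is at most $C\chi$. Since $F_3\le V\chi^{-1}H_3*f_R$, we obtain the bound
\[
C\,H_1^{*2}*H_3^{*2}*f_R(x_R)\le C\,\Gamma^{*4}*f_R(x_R)+C\chi^2R^{4-d}.
\]
Both bounds tend to $0$, by the hypothesis and \eqref{rest}. Since $\varepsilon$ is small, $\liminf h_R(x_R)\ge I/4$. Now let $\psi$ increase to $1$ in the punctured ball.
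\end{proof}

Suppose that the hypothesis of Lemma \ref{lower} holds with $x_R=\lfloor Rx\rfloor$ for a.e.\ $x\in D$. Since $\Gamma^{*4}(x)\le C\jb{x}^{8-d}$, this is the case if $f_R$ is uniform, or if $f_R$ is the unit mass at $y_R$ and $y_R/R$ converges. By Fatou's lemma, $h\ge\Psi_t$ a.e. If $\Psi_t(x)=0$, then $h=0$ a.e.\ near $x$, and so $\Psi_t=0$ near $x$. Since $D$ is connected, we conclude that
\begin{equation}\label{positive}
\int_Dh\,dy>0\ \Longrightarrow\ \Psi_t>0\ \mbox{ in } D,\ \mbox{ and }\ h\ge\Psi_t\ \mbox{ a.e.}
\end{equation}

The last lemma is the estimate of Crandall and Rabinowitz \cite{CR}. We include the proof because of the singular potential $2w_0$.

\begin{Lemma}\label{CR}
If $9\le d\le15$, then $D$ is tame.
\end{Lemma}

\begin{proof}
Let $0<t<\Theta$ and $v=v_t$. By \eqref{veq}, the operator $\cL-2v$ has the positive supersolution $\dot v_t$. Hence
\[
2\int v\,\varphi^2\le\int\big(|\nabla\varphi|^2+2w_0\varphi^2\big)
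\]
for Lipschitz functions $\varphi$ with compact support in $D$. The function $z=(v-1)_+$ has compact support. Let $\alpha=10/3$, so that $(2\alpha-1)/\alpha^2=0.51$. Multiplying the equation for $v$ by $z^{2\alpha-1}$ gives
\[
\int\big((z+1)^2+t\big)z^{2\alpha-1}\ge0.51\int\big(|\nabla z^\alpha|^2+2w_0z^{2\alpha}\big)\ge1.02\int z^{2\alpha+1}.
\]
Therefore $\Vert v\Vert_q\le C$ for $q=2\alpha+1=23/3>d/2$, uniformly in $t$. Choose $r\in(d/2,q)$. Since $-\triangle v\le v^2+t$ and $v=0$ on $\partial D$,
\[
\Vert v\Vert_\infty\le C+C\Vert v^2\Vert_r\le C+C\Vert v\Vert_\infty^{2-q/r}.
\]
As $2-q/r<1$, the lemma follows.
\end{proof}

\begin{proofof}{Theorem \ref{low}}
(A) By Lemma \ref{CR}, we can fix $K>\sup_{t<\Theta}\Vert v_t\Vert_\infty$. Let $p_R^*=p(t_R(K))$. By Lemma \ref{dich}, alternative (i) in \eqref{stop} holds for all large $R$, and $t_R\to\Theta$. Now \eqref{law} is a restatement of \eqref{ode}, and \eqref{flat} follows from Lemma \ref{upper}.

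\vspace{0.1in}

(B) Only the lower bound for $G_p$ remains to be proved. If it fails, there are $p_R$, $x_R$, $y_R$ in the stated ranges such that
\[
G_{p_R}(x_R,y_R)=o\big(\jb{x_R-y_R}^{2-d}+V^{-3/4}\big).
\]
We may assume that $x_R/R\to x\in E$ and $y_R/R\to y\in E$. By Lemma \ref{inside} and the relation $R^{2-d}=o(V^{-3/4})$, we must have
\begin{equation}\label{contra}
|x_R-y_R|\to\infty,\qquad G_{p_R}(x_R,y_R)=o(V^{-3/4}).
\end{equation}

The sequence $(p_R)$ is flat by (A). First take $f_R$ uniform. Then $h_R=S_{p_R}/\chi$ and $\int_Dh\,dy=|D|$. By Lemma \ref{lower} and \eqref{positive}, $S_{p_R}(y_R)\ge c\chi$ along a subsequence.

Next take $f_R$ to be the unit mass at $y_R$. The last inequality shows that the new limit $h$ has positive integral. Applying Lemma \ref{lower} and \eqref{positive} again, we obtain $G_{p_R}(x_R,y_R)\ge c\chi/V\ge cV^{-3/4}$ along a further subsequence. This contradicts \eqref{contra}.
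\end{proofof}

\section{Balls and cubes in high dimensions}\label{sec5}

In this section we write $u_t=-w_t=v_t-w_0$, so that
\[
-\triangle u_t=u_t^2+t\quad\mbox{in } D,\qquad0\le t<\Theta .
\]
Since $w_t$ is maximal, it is invariant under the symmetries of $D$. We will show that the potential $2u_t$ stays strictly below the Hardy potential $(d-2)^2/(4|x|^2)$. For the ball, this is the classical comparison with the singular solution (\cite{JL}, \cite{BV}).

\begin{Lemma}\label{hardy}
Under the hypotheses of Theorem \ref{high}, there is a constant $\kappa<(d-2)^2/8$ such that
\begin{equation}\label{kappa}
u_t(x)\le\kappa\,|x|^{-2},\qquad x\in D\setminus\{0\},\quad0\le t<\Theta .
\end{equation}
\end{Lemma}

\begin{proof}
Write $u=u_t$ and $w=w_t$. Suppose first that $D$ is the ball. Let $\kappa=2(d-4)$, so that $8\kappa<(d-2)^2$ for $d\ge16$. The function $U=\kappa|x|^{-2}$ solves $-\triangle U=U^2$. If \eqref{kappa} fails, then the radial function $z=U-u$ has a first zero $r\in(0,1)$. In $B(0,r)$ we have $z>0$ and
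\[
-\triangle z=(U+u)z-t\le2Uz .
\]
Also $z\in W_0^{1,2}(B(0,r))$, since $d>6$. Hence $\int|\nabla z|^2\le2\kappa\int z^2|x|^{-2}$, which contradicts Hardy's inequality.

Now let $D$ be the cube. Suppose that $\Omega\subset D$ is open, and that $\iota$ is an isometry which maps $\overline\Omega\cap D$ into $D$. We claim that
\begin{equation}\label{iso}
w\circ\iota=w\ \mbox{ on }\partial\Omega\cap D\ \Longrightarrow\ w\circ\iota\le w\ \mbox{ in }\Omega .
\end{equation}
Indeed, the function equal to $\max(w,w\circ\iota)$ in $\Omega$, and to $w$ in $D\setminus\Omega$, is continuous. It is a subsolution by Kato's inequality. By Lemma \ref{pde}, it does not exceed $w$.

Take $\Omega=D\cap\{x_i>s\}$, where $0\le s<1$, and let $\iota$ be the reflection in $\{x_i=s\}$. Then \eqref{iso} shows that $u$ is nonincreasing in each $|x_i|$.

Next, let $\vartheta$ be the polar angle in the $(x_i,x_j)$-plane. Let $\iota$ be the rotation by $\gamma\in(0,\pi/4]$ in this plane, and let
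\[
\Omega=D\cap\{-\gamma/2<\vartheta<\pi/4-\gamma/2\}.
\]
In $\overline\Omega$, the distance from $\vartheta+\gamma$ to $\frac\pi2\Z$ is at least $|\vartheta|$. Therefore $\iota(\overline\Omega\cap D)\subset D$. On the two sides of the wedge, $\iota$ agrees with the reflections in $\{x_j=0\}$ and $\{x_i=x_j\}$, respectively, and these preserve $w$. By \eqref{iso}, $u$ is nondecreasing in $\vartheta$ on $[0,\pi/4]$.

Let $x\ne0$ have nonnegative coordinates, and put $\ell=|x|/\sqrt d$. Unless all coordinates equal $\ell$, there are $i,j$ with $x_i>\ell>x_j$. We rotate this pair towards the diagonal until one of the two equals $\ell$. After at most $d$ such steps we reach $(\ell,\dots,\ell)$. Hence
\[
u(x)\le u(\ell,\dots,\ell)=\min_{[-\ell,\ell]^d}u=:m .
\]
We may assume that $m>0$. Then $\triangle(1/u)\ge1$ in $[-\ell,\ell]^d$. Let $\omega=2\log(2d)$, and let
\[
F(y)=\frac{\ell^2}{\omega^2}\,\log\Big(\frac1d\sum_{i=1}^d\cosh\frac{\omega y_i}\ell\Big).
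\]
Then $\triangle F\le1$ and $F(0)=0$. On the boundary of $[-\ell,\ell]^d$,
\[
F\ge\frac{\ell^2\,(\omega-\log(2d))}{\omega^2}=\frac{\ell^2}{4\log(2d)} .
\]
The maximum principle for the subharmonic function $1/u-F$ gives
\[
0<\frac1{u(0)}\le\frac1m-\frac{\ell^2}{4\log(2d)} .
\]
Thus \eqref{kappa} holds with $\kappa=4d\log(2d)$. For $d\ge200$ we have $32\log(2d)<d-4$, and so $8\kappa<(d-2)^2$.
\end{proof}

\begin{proofof}{Theorem \ref{high}}
(A) By \eqref{veq} and \eqref{kappa},
\[
-\triangle\dot v_t=1+2u_t\dot v_t\le1+2\kappa|x|^{-2}\,\dot v_t .
\]
The function $\dot v_t$ is positive and bounded, and vanishes on $\partial D$. Testing with $(\dot v_t-s)_+$ and letting $s\downarrow0$, we see that $\dot v_t\in W^{1,2}_0(D)$. Hardy's inequality then gives
\[
\Big(1-\frac{8\kappa}{(d-2)^2}\Big)\int_D|\nabla\dot v_t|^2\,dx\le\int_D\dot v_t\,dx .
\]
By Poincar\'e's inequality and \eqref{phi}, $\phi$ is bounded on $[0,\Theta)$.

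Suppose that \eqref{law} holds with $p_R^*=p(t_R^*)$. Since $\chi(p_c)\asymp R^2$, a subsequence of $t^*_R$ converges to some $t^*\in(0,\infty)$. Then $\phi(t)\asymp(t^*-t)^{-1/2}$ for $t<t^*$, $t\ne\Theta$. By Theorem \ref{location}, $t^*\le\Theta$. This contradicts the boundedness of $\phi$.

\vspace{0.1in}

(B) We first observe that $D$ is not tame. Otherwise, Lemma \ref{dich} with $K>\sup_{t<\Theta}\Vert v_t\Vert_\infty$ would show that $\phi$ is unbounded on $[0,\Theta)$.

Suppose now that there is a flat sequence. Take $f_R$ uniform, so that $h_R\le C$ and $\int_Dh\,dy=|D|$. By \eqref{positive}, applied with one fixed $t$, we have $h\ge c>0$ a.e.\ in a small ball $B(0,r)$. Let $v^*=\sup_{t<\Theta}v_t$. The constant in the definition of $\Psi_t$ does not depend on $t$. Hence Lemma \ref{lower} with $x_R=0$, and monotone convergence, yield
\begin{equation}\label{kato0}
\int_{B(0,r)}|y|^{2-d}\,v^*(y)\,dy<\infty .
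\end{equation}

By \eqref{kappa}, $v^*(y)\le C|y|^{-2}$ in $B(0,r)$. Let $0<\rho<r$, $0<s<\frac12$, and $|x|\le\rho$. If $|x-y|>s|x|$, then $|y|\le(1+1/s)|x-y|$. Treating the ball $B(x,s|x|)$ separately, we find that
\[
\int_{B(0,\rho)}\frac{v^*(y)}{|x-y|^{d-2}}\,dy\le Cs^2+C_s\int_{B(0,\rho)}\frac{v^*(y)}{|y|^{d-2}}\,dy .
\]
By \eqref{kato0}, the left side tends to $0$ as $\rho\to0$, uniformly in $x$. Since $-\triangle v_t\le v^*v_t+\Theta$, it follows that, for some fixed small $\rho$,
\[
\sup_{B(0,\rho)}v_t\le\sup_{\partial B(0,\rho)}v^*+C+\frac12\sup_{B(0,\rho)}v_t,\qquad t<\Theta .
\]
Thus $v^*$ is bounded near the origin. Together with \eqref{kappa}, this gives $u_t\le M$ in $D$, with $M$ independent of $t$. In other words, $w_0\ge v_t-M$.

At a maximum point of $v_t$, equation \eqref{veq} gives $2w_0v_t\le v_t^2+t$. Consequently $v_t^2\le2Mv_t+\Theta$ there. So $D$ is tame, which is a contradiction.
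\end{proofof}

\noindent{\bf Remarks.} 1. In the setting of Theorem \ref{high}, estimate \eqref{law} also fails for the susceptibility $S_p(0)$ at the center. Otherwise, by \eqref{conv}, there would be $t^*>0$ with $\dot v_t(0)\asymp(t^*-t)^{-1/2}$ for $t<\min(t^*,\Theta)$. Then $t^*\ge\Theta$ by Lemma \ref{pde}, and $v_t(0)$ would stay bounded. Since $u_t$ is largest at the origin, the last step of the proof above would show that $D$ is tame.

2. The restriction $d\le15$ was used only in Lemma \ref{CR}. Theorem \ref{low} therefore holds for every tame domain, in any dimension $d>8$.

\end{document}
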